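\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\B}{\mathfrak{b}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent(#1$^\circ$)}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

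\title[Taylor Expansions in the Parabolic Signorini Problem]{Convergent Taylor Expansions and Ancient Solutions\\ in the Parabolic Signorini Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions of the parabolic Signorini problem have convergent Taylor expansions at every point of the thin space, once caloric polynomials are replaced by ancient solutions of polynomial growth. We classify these ancient solutions, prove a remainder estimate of the same form as for caloric functions, and identify the solutions in a strip with the convergent formal series. The results hold in all dimensions and require no information on the blowups. They rest on a three-slice inequality for the difference of two solutions, valid at every integer homogeneity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq2$, let $Q_1^+=B_1^+\times(-1,0]$ be the unit half-cylinder in $\R^n_+\times\R$, and let $Q_1'$ be its flat side, where $x_n=0$. Given a function $\varphi$ on $Q_1'$, the \emph{thin obstacle}, we study the solutions of
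\begin{align}
\Delta v-\partial_tv=0&\quad\text{in }Q_1^+,\label{eq:heat}\\
v\geq\varphi,\quad-\partial_{x_n}v\geq0,\quad(v-\varphi)\partial_{x_n}v=0&\quad\text{on }Q_1'.\label{eq:sig}
\end{align}
This is the \emph{parabolic Signorini problem}. It models diffusion through a semipermeable wall and temperature control on a boundary, see \cite{DL}. The \emph{free boundary} is the relative boundary of $\{v>\varphi\}$ in $Q_1'$.

The local theory of this problem was developed by Danielli, Garofalo, Petrosyan, and To \cite{DGPT}. They proved that solutions belong to $H^{3/2,3/4}_\loc$, which is optimal. By generalizing Poon's monotonicity formula \cite{Poo}, they attached to each free boundary point a \emph{frequency} $\kappa\geq3/2$, the degree of homogeneity of the blowups. They proved the regularity of the free boundary at points with $\kappa=3/2$. At points where $\kappa$ is an even integer they obtained a Taylor expansion
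\begin{equation}\label{eq:DGPT}
v-\varphi=q_\kappa+o(\|(x,t)\|^\kappa),\qquad t\leq0,
\end{equation}
with a polynomial $q_\kappa$. They left open which values of $\kappa$ occur.

For the heat equation, the local behavior of a solution is described to all orders by caloric polynomials. The expansion \eqref{eq:DGPT} thus leads to two questions:
\begin{itemize}
\item which global solutions take the place of caloric polynomials in \eqref{eq:heat}--\eqref{eq:sig};
\item whether they describe an arbitrary solution at an arbitrary point, to all orders, and whether they determine it.
\end{itemize}

Expansions have so far been obtained one frequency at a time. Shi \cite{Shi} found rates of convergence at even frequencies, and Arya and Shi \cite{AS} treated these frequencies for variable coefficients. Carducci, Colombo, and Torres-Latorre \cite{CCT} proved the uniqueness of blowups at odd frequencies, with a rate, and derived higher order expansions at points of frequency three for solutions increasing in time. In the time-independent case, integer frequencies are treated in \cite{GP,CSV,FJ,SY1}, the frequency $7/2$ in $\R^3$ in \cite{SY2}, and the points outside a lower dimensional set in \cite{FSe}. Each of these arguments starts from an explicit blowup. None of them applies at a point whose blowups are unknown.

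Concerning global solutions, Eberle, Ros-Oton, and Weiss \cite{ERW} parametrized by polynomials the time-independent solutions with polynomial growth and compact coincidence set; see also \cite{EY}. Fern\'andez-Real and Yu \cite{FY} studied those with bounded positivity set. The two classes are defined by geometric restrictions, and the time-dependent case is not covered.

\subsection{Overview of the main results}
We answer both questions in every dimension. Suppose first that $\varphi=0$. Locally this includes all real analytic obstacles, since one can subtract a caloric extension of $\varphi$ that is even in $x_n$.

An \emph{ancient solution} is a solution in $\R^n_+\times(-\infty,0]$. For an integer $m\geq1$, let $\cA_m$ be the set of ancient solutions such that, as $\|(x,t)\|=(|x|^2+|t|)^{1/2}\to\infty$,
\begin{equation}\label{eq:Am}
u=O(\|(x,t)\|^m)\ \text{ if $m$ is odd},\qquad u=o(\|(x,t)\|^m)\ \text{ if $m$ is even}.
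\end{equation}
Every ancient solution of polynomial growth lies in some $\cA_m$. Our first result, Theorem~\ref{thm:ancient}, is a complete parametrization of these sets. \emph{The moments
\[
\int_{\R^n_+}x^k\,u(x,-1)\,e^{-|x|^2/4}\,dx,\qquad |k|<m,\quad k_n\text{ even},
\]
can be prescribed arbitrarily, and they determine $u\in\cA_m$ uniquely.} Thus $\cA_m$, although it is not a linear space, is a Lipschitz copy of the space of caloric polynomials of degree less than $m$ that are even in $x_n$.

Our central result is that the elements of $\cA_m$ act as Taylor polynomials. By Theorem~\ref{thm:taylor}, \emph{every bounded solution $u$ in $Q_1^+$ has, for each $m$, a canonical approximant $P_m\in\cA_m$ at the origin, and
\begin{equation}\label{eq:intro-rem}
|u(x,t)-P_m(x,t)|\leq C^m\big(|x|^2+m|t|\big)^{m/2}\sup_{Q_1^+}|u|\quad\text{in }Q_{1/2}^+,
\end{equation}
where $C$ depends only on $n$.} Nothing is assumed about the origin. In particular, $P_m(\cdot,0)\to u(\cdot,0)$ geometrically in a ball of dimensional radius. So a solution, which in general has only $3/2$ derivatives, obeys across its free boundary the estimate that expresses the spatial analyticity of caloric functions.

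For solutions in a strip $\R^n_+\times(-\rho^2,0]$ we prove more. By Theorem~\ref{thm:strip}, \emph{the approximants at a single point converge to the solution in the whole strip, and the map $u\mapsto(P_m)$ is a bijection onto the formal solutions that pass a root test.} This is a nonlinear version of the expansions in heat polynomials of Rosenbloom and Widder \cite{RW}. It follows that two solutions in a strip that agree to infinite order at one point of the thin space are identical.

For obstacles of class $H^{\ell,\ell/2}$, the setting of \cite{DGPT}, we obtain expansions with remainder $O(\|(x,t)\|^m)$ for every integer $m<\ell$, see Theorem~\ref{thm:obstacle}. This extends \eqref{eq:DGPT} to all points and to higher orders.

The proofs require control of the \emph{difference} of two solutions, to which Poon's formula does not apply. Let $\|w\|_r$ be the Gaussian $L_2$ norm of $w$ at time $-r^2$. We show that the difference $w$ of any two solutions in a strip satisfies
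\begin{equation}\label{eq:intro-three}
\frac{\|w\|_r}{r^m}\leq C^m\Big(\frac{\|w\|_{r_1}}{r_1^m}+\frac{\|w\|_{r_2}}{r_2^m}\Big),\qquad r_1<r<r_2,
\end{equation}
for every \emph{integer} $m\geq1$; see Theorem~\ref{thm:three} for a sharper form. The only boundary information used is the sign $w\,\partial_{x_n}w\geq0$. The reason for \eqref{eq:intro-three} is that, in self-similar variables, the symbol of the Dirichlet-to-Neumann map has nonnegative real part on the vertical lines through the integers (Lemma~\ref{lem:1D}).

We do not prove that blowups are unique, and we do not determine the possible frequencies. Our results reduce both problems, for all obstacles, to questions about the action of dilations on the finite-dimensional sets $\cA_m$, see Remark~\ref{rem:open}.

\subsection{Related methods}
Several ideas that we use come from other problems. The sign of the Dirichlet-to-Neumann symbol at real homogeneities underlies the frequency gaps of Franceschini and Savin \cite{FSa}. Weighted positivity obtained from a Mellin symbol is the basis of the work of Mayboroda and Maz'ya \cite{MM} on polyharmonic functions. The sets $\cA_m$ resemble inertial manifolds \cite{FST}, and we borrow from that theory the Fourier transform in time \cite{Mik} and the use of self-similar variables \cite{GW}. There, a spectral gap dominates a Lipschitz nonlinearity. Here the nonlinearity is a constraint, and there is no such gap. Our construction of ancient solutions follows the topological scheme used for the Navier--Stokes equations by Constantin, Foias, Kukavica, and Majda \cite{CFKM}.

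\subsection{Structure of the paper}
\begin{itemize}
\item Sections~\ref{sec:not} and~\ref{sec:known} contain the notation and the known results that we use.
\item In Section~\ref{sec:classes} we pass to self-similar variables and introduce a class that contains all differences of solutions.
\item In Section~\ref{sec:gauss} we prove the basic estimates for this class. In Section~\ref{sec:three} we combine them into the three-slice inequality.
\item In Section~\ref{sec:ancient} we classify the ancient solutions.
\item In Section~\ref{sec:taylor} we construct the Taylor approximants and prove \eqref{eq:intro-rem}.
\item Section~\ref{sec:strip} treats the convergence in strips.
\end{itemize}

\section{Notation and preliminaries}\label{sec:not}

\subsection{Notation}
We write $x=(x',x_n)$, $Q_r^+=B_r^+\times(-r^2,0]$, and $S_r^+=\R^n_+\times(-r^2,0]$. The spaces $H^{\ell,\ell/2}$ and $W^{2,1}_2$ are as in \cite[Section~2]{DGPT}. We set
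\[
G(x,t)=(-4\pi t)^{-n/2}e^{|x|^2/4t}\quad(t<0),\qquad
\|w\|_r^2=\int_{\R^n_+}w(x,-r^2)^2G(x,-r^2)\,dx .
\]
Throughout, $m\geq1$ is an integer. The constants $C,c>0$ depend only on $n$, unless stated otherwise, and may change from line to line. We write
\[
A\lesssim B\quad\text{if}\quad A\leq Cm^CB .
\]

\subsection{Gaussian spaces}
Let $d\gamma=(2\pi)^{-n/2}e^{-|y|^2/2}dy$ on $\R^n_+$ and $d\gamma'=(2\pi)^{-n/2}e^{-|y'|^2/2}dy'$ on $\{y_n=0\}$. Let $\cH=L_2(\gamma)$, with norm $\|\cdot\|$ and product $\ip{\cdot}{\cdot}$. Let $\cV$ be the space with norm $\|v\|_\cV^2=\|v\|^2+\|\nabla v\|^2$. The embedding $\cV\subset\cH$ is compact, and traces satisfy $\|v\|_{\gamma'}\leq C\|v\|_\cV$, where $\|\cdot\|_{\gamma'}$ is the norm of $L_2(\gamma')$. We denote by $\cV_0$ the functions in $\cV$ with zero trace, and by $\cK$ those with nonnegative trace. We put
\[
L=-\Delta+y\cdot\nabla,\qquad \B(v,w)=\ip{\nabla v}{\nabla w}-m\ip vw .
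\]

Let $h_j$ be the Hermite polynomials, orthonormal for the standard Gaussian measure on $\R$, and let $h_k$ be their products, for multi-indices $k$. Then $Lh_k=|k|h_k$. Moreover, $h_j(0)^2$ is comparable to $(1+j)^{-1/2}$ for even $j$, and $h_j'(0)^2$ is comparable to $j^{1/2}$ for odd $j$. Let $\cN_j$ and $\cD_j$ be the spans of the $h_k$ with $|k|=j$ and $k_n$ even or odd, respectively. These are the Neumann and Dirichlet eigenspaces of $L$, and $\cH=\bigoplus\cN_j=\bigoplus\cD_j$. The spaces
\[
\cN_{<m}=\bigoplus_{j<m}\cN_j,\qquad\cD_{\leq m}=\bigoplus_{j\leq m}\cD_j
\]
have \emph{the same dimension}. We denote by $\Pi^-$ the orthogonal projection onto $\cN_{<m}$, and by $\Pi^+$ the one onto the orthogonal complement of $\cD_{\leq m}$.

The space $\cE=\cN_m+\cD_m$ has the orthogonal basis
\begin{equation}\label{eq:basis}
h_{k}(y')\,h_{m-|k|}(y_n),\qquad k\in\mathbb Z_+^{n-1},\quad|k|\leq m .
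\end{equation}
In particular $\cN_m\perp\cD_m$. Every $v\in\cH$ splits orthogonally as $v=\alpha+\beta+v^\perp$, with $\alpha\in\cN_m$, $\beta\in\cD_m$, and $v^\perp\perp\cE$. For $\alpha\in\cN_m$, $\beta\in\cD_m$, and $w\in\cV$, Green's formula gives
\begin{equation}\label{eq:green}
\B(\alpha,w)=0,\qquad\B(\beta,w)=-\int w\,\partial_n\beta\,d\gamma' .
\end{equation}
Hence $\|\eta\|_\cV^2=(m+1)\|\eta\|^2$ for $\eta\in\cE$, and $\|v^\perp\|_\cV\lesssim\|v\|_\cV$. From \eqref{eq:basis} we also see that
\begin{equation}\label{eq:traces}
\|\alpha\|\lesssim\|\alpha\|_{\gamma'}\lesssim\|\alpha\|,\qquad\|\beta\|\lesssim\|\partial_n\beta\|_{\gamma'}\lesssim\|\beta\|,
\end{equation}
and that the traces of $\alpha$ and $\partial_n\beta$ have parities $(-1)^m$ and $(-1)^{m-1}$ under $y'\mapsto-y'$.

\section{Known existence and regularity results}\label{sec:known}

We use four known facts.

\emph{Local estimates.} Let $u$ be a bounded solution in $Q_1^+$, with $\varphi=0$, of the variational inequality for \eqref{eq:heat}--\eqref{eq:sig}, with $\nabla u$ and $\partial_tu$ locally square integrable. Then
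\begin{equation}\label{eq:local}
\|u\|_{H^{3/2,3/4}(Q_{7/8}^+)}+\|u\|_{W^{2,1}_2(Q_{7/8}^+)}\leq C\sup_{Q_1^+}|u| .
\end{equation}
See \cite{AU} and \cite[Section~3 and Theorem~9.1]{DGPT}. The bound of $\nabla u$ by $\sup|u|$ is in the proof of \cite[Lemma~11.4]{DGPT}. By a \emph{solution} we mean a function that has this regularity locally, up to the thin space.

\emph{Subtraction of the obstacle} \cite[Proposition~4.4]{DGPT}. Let $v$ be a solution with $\varphi\in H^{\ell,\ell/2}$, where $\ell\geq2$. Let $q$ be the parabolic Taylor polynomial of $\varphi$ at the origin, so that $\varphi-q=O(\|(x',t)\|^\ell)$. Let $\tilde q$ be its caloric extension even in $x_n$, and let $\psi(x)$ be a cutoff function that is even in $x_n$ and equals $1$ on $B_{1/2}$. Then
\begin{equation}\label{eq:reduce}
u=\big(v-\tilde q-(\varphi-q)\big)\psi
\end{equation}
satisfies \eqref{eq:sig} with zero obstacle, and $f=\Delta u-\partial_tu$ is bounded and satisfies $|f|\leq M\|(x,t)\|^{\ell-2}$ for some $M$. This construction does not require the origin to lie on the free boundary. If it does, and has frequency $\kappa<\ell$, then the \emph{blowups} are the limits of $u(rx,r^2t)/H_u(r)^{1/2}$ as $r\to0$, where $H_u(r)=r^{-2}\int_{S_r^+}u^2G$. For any $\kappa'>\kappa$ one has $H_u(r)\geq r^{2\kappa'}$ for small $r$, see \cite[Theorem~7.3 and Lemma~7.4]{DGPT}.

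\emph{Gradient flows} \cite[Chapter~III]{Bre}. The functional equal to $\frac12\|\nabla v\|^2$ on $\cK$ and to $+\infty$ elsewhere is convex, lower semicontinuous, and densely defined on $\cH$. Its gradient flow is a continuous semigroup of contractions $T_s:\cH\to\cH$. It satisfies $T_s0=0$ and $\|T_1g\|_\cV\leq C\|g\|$, and its orbits are locally Lipschitz for $s>0$.

\emph{The Remez inequality} \cite{BG}. If $p$ is a polynomial of degree at most $m$ on $\R^d$, $K$ is a convex body, and $E\subset K$ has positive measure, then
\begin{equation}\label{eq:remez}
\sup_K|p|\leq\big(4d\,|K|/|E|\big)^m\sup_E|p| .
\end{equation}

\section{Classes of solutions}\label{sec:classes}

If $\Delta u-\partial_tu=f$, we set $r=e^{-s}$ and
\[
U(y,s)=u(\sqrt2\,ry,-r^2),\qquad F(y,s)=-2r^2f(\sqrt2\,ry,-r^2).
\]
Then $\partial_sU+LU=F$ and $\|U(s)\|=\|u\|_r$. Note that $s\to+\infty$ corresponds to small scales. The functions in $\cN_m$ and $\cD_m$, multiplied by $e^{-ms}$, correspond to the caloric polynomials that are homogeneous of degree $m$ and even or odd in $x_n$.

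\begin{definition}[Flows]\label{def:flow}
Let $I$ be an interval and $F\in L_{2,\loc}(I;\cH)$. A function $U\in C(I;\cH)\cap L_{2,\loc}(I;\cV)$ is a \emph{flow with forcing $F$} if $U'\in L_{2,\loc}(I^\circ;\cH)$ and, for a.e.\ $s$, we have $U(s)\in\cK$ and
\begin{equation}\label{eq:VI}
\ip{U'-F}{\eta}+\ip{\nabla U}{\nabla\eta}\geq0\quad\text{for all }\eta\in\cK,\text{ with equality for }\eta=U(s).
\end{equation}
The flow is \emph{free} if $F=0$.
\end{definition}

Free flows are exactly the orbits of $T_s$. A function in $W^{2,1}_2$ with bounded support that satisfies \eqref{eq:sig} with zero obstacle gives a flow. By \eqref{eq:local}, a solution in a strip with zero obstacle and polynomial growth gives a free flow. If $U$ is a flow and $\chi(s)\geq0$ is Lipschitz, then $\chi U$ is a flow with forcing $\chi F+\chi'U$.

\begin{lemma}[Pointwise bound]\label{lem:point}
Let $u_1,u_2$ correspond to flows on $[-\log r,\infty)$, with bounded right-hand sides $f_1,f_2$. Extend $w=u_1-u_2$ and $f=f_1-f_2$ evenly in $x_n$. Then, for $-r^2<t<0$,
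\[
|w(x,t)|\leq C\Big(1+\frac t{r^2}\Big)^{-n/4}e^{|x|^2/4r^2}\|w\|_r+\int_{-r^2}^t\int_{\R^n}|f(z,\tau)|\,G(x-z,\tau-t)\,dz\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $Z\geq0$ solve $Z'+LZ=|F_1-F_2|$ with the Neumann condition and with initial value $|U_1-U_2|$. Put $\eta=(U_1-U_2-Z)^+$. Both $U_1-\eta$ and $U_2+\eta$ belong to $\cK$. Using them in \eqref{eq:VI}, we get $\frac d{ds}\|\eta\|^2\leq0$, so $\eta=0$. By symmetry, $|U_1-U_2|\leq Z$. In the original variables, $Z$ is given by Duhamel's formula for the heat equation in $\R^n$. To its first term we apply the Cauchy--Schwarz inequality and the identity
\[
\int_{\R^n}\frac{G(x-z,-\theta r^2)^2}{G(z,-r^2)}\,dz=\big(\theta(2-\theta)\big)^{-n/2}\exp\frac{|x|^2}{2(2-\theta)r^2},
\]
where $\theta=1+t/r^2\in(0,1)$.
\end{proof}

Taking $u_2=0$, we see that a free flow on a half-line $(-\log\rho,\infty)$ corresponds to a function that is locally bounded up to $t=0$. By \eqref{eq:local}, this function is a solution in $S_\rho^+$. We call such solutions \emph{Gaussian}, and we identify them with their flows.

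\begin{definition}[Differences]\label{def:W}
For $F\in L_{1,\loc}(I;\cH)$, we say that $W\in\cW(I,F)$ if $W\in C(I;\cH)\cap L_{2,\loc}(I;\cV)$ and, in the sense of distributions in $s$,
\begin{align}
\tfrac d{ds}\ip W\eta+\B(W,\eta)&=\ip F\eta&&\text{for all }\eta\in\cV_0,\label{eq:W1}\\
\tfrac12\tfrac d{ds}\ip W{\zeta W}+\B(W,\zeta W)&\leq\ip F{\zeta W}&&\text{for all Lipschitz }\zeta(y)\in[0,1].\label{eq:W2}
\end{align}
We always write $W=\alpha+\beta+R$, where $\alpha(s)\in\cN_m$, $\beta(s)\in\cD_m$, and $R=W^\perp$.
\end{definition}

If $U_1,U_2$ are flows, then
\[
W=e^{ms}(U_1-U_2)\in\cW\big(I,e^{ms}(F_1-F_2)\big).
\]
To get \eqref{eq:W2}, use $U_1-\zeta(U_1-U_2)$ and $U_2+\zeta(U_1-U_2)$ in \eqref{eq:VI} and add. The class $\cW$ also contains the solutions of $W'+(L-m)W=F$ with the Dirichlet or the Neumann condition. Two elements defined on adjacent intervals can be joined if they agree at the common endpoint. Finally, \eqref{eq:W2} with $\zeta=1$ gives
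\begin{equation}\label{eq:forward}
\|W(s)\|\leq e^{m(s-s')}\Big(\|W(s')\|+\int_{s'}^s\|F\|\Big),\qquad s'\leq s .
\end{equation}

\section{Estimates in Gaussian spaces}\label{sec:gauss}

The integrality of $m$ enters through the following one-dimensional fact. In its statement and proof, norms refer to the standard Gaussian measure on $(0,\infty)$.

\begin{lemma}[Positivity on integer lines]\label{lem:1D}
Let $\nu\leq m$ be an integer and let $\xi\neq0$ be real. Suppose that $\|\phi\|+\|\phi'\|<\infty$ and
\[
-\phi''+y\phi'=(\nu+i\xi)\phi\quad\text{on }(0,\infty).
\]
Let $\phi^\perp$ be the component of $\phi$ orthogonal to $h_\nu$, with $\phi^\perp=\phi$ if $\nu<0$. Then
\[
\|\phi^\perp\|^2\leq Cm^{3/2}\big(\|\phi'\|^2-\nu\|\phi\|^2\big).
\]
\end{lemma}

\begin{proof}
The case $\nu<0$ is obvious. Let $\nu\geq0$ and $\phi\neq0$. By conjugation we may assume that $\xi>0$. Put $\lambda=\nu+i\xi$.

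\step1 The function $\phi$ is a multiple of $e^{y^2/4}D_\lambda(y)$, where $D_\lambda$ is the parabolic cylinder function, because the other solutions are not square integrable. The values of $D_\lambda$ and $D_\lambda'$ at $0$ \cite[\S12.2]{DLMF} and the reflection formula give
\[
-\frac{\phi'(0)}{\phi(0)}=\sqrt2\,\frac{\Gamma(\frac{1-\lambda}2)}{\Gamma(-\frac\lambda2)}=-\sqrt2\,\tan\Big(\frac{\pi\lambda}2\Big)\frac{\Gamma(1+\frac\lambda2)}{\Gamma(\frac12+\frac\lambda2)} .
\]
Since $\nu$ is an integer, the tangent equals $i\tanh(\pi\xi/2)$ or $i\coth(\pi\xi/2)$. By the series for $\Gamma'/\Gamma$, the last quotient has argument
\[
\theta=\sum_{j\geq0}\int_{a+j}^{a+j+1/2}\frac{\xi/2}{\sigma^2+\xi^2/4}\,d\sigma,\qquad a=\frac{\nu+1}2 .
\]
The integrand is decreasing, and its integral over $(a,\infty)$ is $\arctan\frac\xi{\nu+1}$. Hence
\[
\frac12\arctan\frac\xi{\nu+1}\leq\theta<\frac\pi2 .
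\]
Integrating by parts, we find
\[
\|\phi'\|^2-\lambda\|\phi\|^2=-(2\pi)^{-1/2}\phi'(0)\overline{\phi(0)},
\]
and the right-hand side is a positive multiple of $-ie^{i\theta}=\sin\theta-i\cos\theta$. Comparing real and imaginary parts, we obtain
\begin{equation}\label{eq:tan}
\|\phi'\|^2-\nu\|\phi\|^2=\xi\tan\theta\,\|\phi\|^2\geq c\,\frac{\min\{\xi^2,1\}}{\nu+1}\|\phi\|^2 .
\end{equation}

\step2 The $h_j$ with $j\equiv\nu\pmod2$ form an orthogonal basis on the half-line, and they all have the same norm. By Green's formula,
\[
(\lambda-j)\ip\phi{h_j}=(2\pi)^{-1/2}\big(\phi'(0)h_j(0)-\phi(0)h_j'(0)\big).
\]
Put $c_j=h_j(0)^2$ if $\nu$ is even, and $c_j=h_j'(0)^2$ if $\nu$ is odd. Then
\[
\frac{\|\phi^\perp\|^2}{\|\phi\|^2}\leq\sum_{j\neq\nu}\frac{|\ip\phi{h_j}|^2}{|\ip\phi{h_\nu}|^2}\leq\xi^2\sum_{j\neq\nu}\frac{c_j}{c_\nu(j-\nu)^2}\leq C\sqrt{\nu+1}\,\xi^2 .
\]
The left-hand side is also at most $1$. Together with \eqref{eq:tan}, this proves the lemma.
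\end{proof}

We next show that the component of $W$ in $\cE$ moves slowly when $R$ is small.

\begin{lemma}\label{lem:slow}
Let $W\in C(I;\cH)\cap L_{2,\loc}(I;\cV)$ satisfy \eqref{eq:W1}. There is a locally absolutely continuous $\omega:I\to\cE$ such that $\|\omega\|\lesssim\|W\|$ and, a.e.\ in $I$,
\[
\|W-\omega\|_\cV\lesssim\|R\|_\cV,\qquad\|\omega'\|\lesssim\|R\|_\cV+\|F\| .
\]
\end{lemma}

\begin{proof}
In the basis \eqref{eq:basis}, the form $\ip\eta{y_n^2\eta}$ is diagonal, and it is at least $\|\eta\|^2$. The three-term recurrence gives $\|y_n^2\eta\|_\cV\lesssim\|\eta\|$ for $\eta\in\cE$. Define $\omega(s)\in\cE$ by requiring $\ip{W-\omega}{y_n^2\eta}=0$ for all $\eta\in\cE$. Then $\ip{\omega-\alpha-\beta}{y_n^2\eta}=\ip R{y_n^2\eta}$, which gives the first two bounds. Since $y_n^2\eta\in\cV_0$, it follows from \eqref{eq:W1} and \eqref{eq:green} that
\[
\tfrac d{ds}\ip\omega{y_n^2\eta}=-\B(R,y_n^2\eta)+\ip F{y_n^2\eta} .
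\]
This gives the third bound.
\end{proof}

The form $\B$ is indefinite in general. On solutions it becomes coercive after integration in $s$.

\begin{proposition}[Coercivity]\label{prop:coer}
Let $W\in\cW(\R,F)$, with $\cF=\int_\R\|F\|<\infty$ and $R\in L_2(\R;\cV)$. Then
\[
c\,m^{-C}\int_\R\|R\|_\cV^2\leq\int_\R\B(R,R)+Cm^C\cF^2 .
\]
\end{proposition}

\begin{proof}
\step1 We first remove the forcing. Expand in the tangential polynomials $h_k(y')$. Impose the Dirichlet condition on the modes with $m-|k|$ even, and the Neumann condition on the others. The eigenvalues $\mu$ of $L-m$ are then odd integers. So $Z'+(L-m)Z=F$ has a solution on $\R$, given on each eigenspace by convolution with $\pm e^{-\mu s}\mathbf 1_{\{\mu s>0\}}$. The squared $L_2$ norm of this kernel is $1/(2|\mu|)$. On the eigenspace we have $\|v\|_\cV^2=(1+m+\mu)\|v\|^2\leq(m+2)|\mu|\|v\|^2$. By Minkowski's inequality,
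\begin{equation}\label{eq:Z}
\int_\R\|Z\|_\cV^2\lesssim\cF^2 .
\end{equation}
The function $Y=W-Z$ satisfies \eqref{eq:W1} with zero forcing, and $Y^\perp\in L_2(\R;\cV)$.

\step2 Let $\omega$ be given by Lemma~\ref{lem:slow} for $Y$, and put $X=Y-\omega$. Then $X\in L_2(\R;\cV)$ and $\omega'\in L_2(\R;\cE)$. For $\eta\in\cV_0$,
\[
\tfrac d{ds}\ip X\eta+\B(X,\eta)=-\ip{\omega'}\eta .
\]
Take the Fourier transform $\hat X(\xi)=\int Xe^{i\xi s}ds$, and extend the forms sesquilinearly. For a.e.\ $\xi\neq0$, the function $\phi=\hat X(\xi)+\frac i\xi\widehat{\omega'}(\xi)$ satisfies
\begin{equation}\label{eq:phi}
\B(\phi,\eta)=i\xi\ip\phi\eta\quad\text{for all }\eta\in\cV_0,\qquad\text{and}\qquad\phi^\perp=\widehat{Y^\perp}(\xi).
\end{equation}
The coefficient $\phi_k(y_n)$ of $h_k(y')$ in $\phi$ solves the equation of Lemma~\ref{lem:1D} with $\nu=m-|k|$. Summing over $k$ and using \eqref{eq:basis}, we get $\|\phi^\perp\|^2\lesssim\B(\phi,\phi)$.

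Let $\beta_\phi$ be the component of $\phi$ in $\cD_m$. By \eqref{eq:green} and \eqref{eq:phi},
\[
\B(\phi^\perp,\phi^\perp)=\B(\phi,\phi)-2\Re\B(\phi,\beta_\phi)=\B(\phi,\phi),
\]
because $\B(\phi,\beta_\phi)=i\xi\|\beta_\phi\|^2$. Since $\|v\|_\cV^2=\B(v,v)+(m+1)\|v\|^2$, we conclude that $\|\phi^\perp\|_\cV^2\lesssim\B(\phi^\perp,\phi^\perp)$. By Plancherel's theorem,
\[
\int_\R\|Y^\perp\|_\cV^2\lesssim\int_\R\B(Y^\perp,Y^\perp).
\]

\step3 Finally, $R=Y^\perp+Z^\perp$ and $|\B(v,w)|\leq m\|v\|_\cV\|w\|_\cV$. The claim follows from \eqref{eq:Z} and Young's inequality.
\end{proof}

It remains to control $\alpha$ and $\beta$. The sign condition prevents them from being large at the same time.

\begin{lemma}[Neumann--Dirichlet alternative]\label{lem:alt}
Let $I$ be an interval of length $1$, and let $W\in\cW(I,F)$. Put
\[
\delta=\Big(\int_I\|R\|_\cV^2\Big)^{1/2}+\int_I\|F\| .
\]
Then the following hold for a.e.\ $s\in I$.
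\begin{enumerate}[label=\textup{(\roman*)}]
\item $\min\{\|\alpha(s)\|,\|\beta(s)\|\}\leq C^m(\delta+\|R(s)\|_\cV)$.
\item Suppose that $W=e^{ms}U$ for a free flow $U$. If $m$ is odd, then $\|\alpha(s)\|\lesssim\|R(s)\|_\cV$. If $m$ is even, then $\|\beta(s)\|\lesssim\delta+\|R(s)\|_\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s$, and write $\omega_0=\omega(s)=\alpha_0+\beta_0$ with $\alpha_0\in\cN_m$ and $\beta_0\in\cD_m$. By Lemma~\ref{lem:slow},
\begin{equation}\label{eq:near}
\int_I\|W-\omega_0\|_\cV^2\lesssim\delta^2,\qquad\|\alpha(s)-\alpha_0\|+\|\beta(s)-\beta_0\|\lesssim\|R(s)\|_\cV .
\end{equation}
Fix a smooth $\chi\geq0$ with integral $1$, supported inside the second half of $I$. By \eqref{eq:near} and \eqref{eq:forward}, we have $\|W\|\leq C^m(\|\omega_0\|+\delta)$ on the support of $\chi$.

\step1 We first find a test function $\zeta(y')\in[0,1]$ such that
\begin{equation}\label{eq:zeta}
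|\nabla\zeta|\leq C^m,\qquad-\int\zeta\,\alpha_0\,\partial_n\beta_0\,d\gamma'\geq C^{-m}\|\alpha_0\|\|\beta_0\| .
\end{equation}
We may assume that $\alpha_0,\beta_0\neq0$. Let $B$ be the ball of radius $\sqrt m$ about $0$ in $\R^{n-1}$, and let $p_1,p_2$ be the traces of $\alpha_0,\partial_n\beta_0$. By homogeneity we may assume that $\sup_B|p_i|=1$.

By \eqref{eq:remez}, $|p_i(y')|\leq C^m(1+|y'|/\sqrt m)^{Cm}$. Integrating and using \eqref{eq:traces}, we get $\|\alpha_0\|,\|\beta_0\|\leq C^m$. By Markov's inequality, we also get $|\nabla(p_1p_2)|\leq C^m$ on $2B$. By \eqref{eq:remez} again, each $|p_i|$ is at least $C^{-m}$ on three quarters of $B$. Hence $|p_1p_2|\geq C^{-m}$ at some point of $B$.

The polynomial $p_1p_2$ is odd. Therefore $p_1p_2\leq-C^{-m}$ on a ball of radius $C^{-m}$ contained in $2B$. The density of $\gamma'$ is at least $C^{-m}$ there. A bump function on that ball satisfies \eqref{eq:zeta}.

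\step2 Integrate \eqref{eq:W2} against $\chi$, and replace $W$ by $\omega_0$ on the left-hand side, using \eqref{eq:near}. The term with $\chi'$ then vanishes, and we obtain
\[
\B(\omega_0,\zeta\omega_0)\leq C^m\delta\,(\|\omega_0\|+\delta).
\]
By \eqref{eq:green}, the left-hand side equals $-\int\zeta\alpha_0\partial_n\beta_0\,d\gamma'$. Thus
\[
\|\alpha_0\|\|\beta_0\|\leq C^m\delta\,(\|\alpha_0\|+\|\beta_0\|+\delta).
\]
So $\min\{\|\alpha_0\|,\|\beta_0\|\}\leq C^m\delta$, and (i) follows from \eqref{eq:near}.

\step3 Let $W=e^{ms}U$ be as in (ii). If $m$ is odd, then the trace of $\alpha$ is odd, and $\alpha+R\geq0$ on the thin space. Hence $\|\alpha\|_{\gamma'}=\sqrt2\|\alpha^-\|_{\gamma'}\leq\sqrt2\|R\|_{\gamma'}$, and we use \eqref{eq:traces}.

If $m$ is even, then the trace $p$ of $\partial_n\beta_0$ is odd. The function $\eta(y)=p^+(y')$ belongs to $\cK$, and $\|\eta\|_\cV\lesssim\|\beta_0\|$. By \eqref{eq:VI}, we have $\frac d{ds}\ip W\eta+\B(W,\eta)\geq0$. Integrating against $\chi$ and using \eqref{eq:near}, we get
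\[
\tfrac12\|p\|_{\gamma'}^2=-\B(\omega_0,\eta)\lesssim\delta\|\beta_0\| .
\]
By \eqref{eq:traces}, $\|\beta_0\|\lesssim\delta$. This completes the proof.
\end{proof}

\section{The three-slice inequality}\label{sec:three}

We say that a function $g$ of $s$ tends to zero \emph{in the mean} if $\int_s^{s+1}\|g\|^2\to0$.

\begin{definition}[Types at infinity]
A function $W$ is of \emph{Dirichlet type at $-\infty$} if it is bounded in $\cH$ near $-\infty$ and $\alpha\to0$ in the mean as $s\to-\infty$. It is of \emph{Neumann type at $+\infty$} if it is bounded in $\cH$ near $+\infty$ and $\beta\to0$ in the mean as $s\to+\infty$.
\end{definition}

Both conditions are linear in $W$. The substitute for the frequency function is the indefinite quantity
\[
J(s)=\|W\|^2-2\|\beta\|^2=\|\alpha\|^2-\|\beta\|^2+\|R\|^2 .
\]

\begin{proposition}\label{prop:line}
Let $W\in\cW(\R,F)$ be of Dirichlet type at $-\infty$ and of Neumann type at $+\infty$. Suppose that $\cF=\int_\R\|F\|$ and $D=\int_\R\|R\|_\cV^2$ are finite. Then
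\begin{equation}\label{eq:poly}
D+\sup_\R|J|\lesssim\Theta:=\cF^2+\int_\R\|F\|\|W\|,
\end{equation}
and $\sup_\R\|W\|^2+D\leq C^m\cF^2$.
\end{proposition}

\begin{proof}
\step1 Since $\cD_m\subset\cV_0$, equation \eqref{eq:W1} gives
\[
\tfrac12\tfrac d{ds}\|\beta\|^2=-\B(W,\beta)+\ip F\beta .
\]
By \eqref{eq:green}, we have $\B(W,\beta)=\B(R,\beta)$ and $\B(W,W)=\B(R,R)+2\B(R,\beta)$. When we combine this with \eqref{eq:W2} for $\zeta=1$, the mixed terms cancel:
\begin{equation}\label{eq:J}
\tfrac12J'\leq-\B(R,R)+\ip F{W-2\beta}\leq-\B(R,R)+\|F\|\|W\| .
\end{equation}
There are sequences $a_j\to-\infty$ and $b_j\to+\infty$ such that $\alpha(a_j)$, $R(a_j)$, $\beta(b_j)$, and $R(b_j)$ tend to zero. Then $\limsup J(a_j)\leq0\leq\liminf J(b_j)$. Integrating \eqref{eq:J} over $[a_j,b_j]$, we find $\int_\R\B(R,R)\leq\Theta$. By Proposition~\ref{prop:coer}, $D\lesssim\Theta$.

Integrating instead over $[a_j,s]$ and over $[s,b_j]$, and using $-\B(R,R)\leq m\|R\|^2$, we find $|J(s)|\leq2mD+2\Theta$. This proves \eqref{eq:poly}.

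\step2 Let $M=\sup_\R\|W\|$, which is finite. Given $s$, choose $s'\in[s-1,s]$ such that $\|R(s')\|_\cV^2\leq D$ and Lemma~\ref{lem:alt}(i) holds at $s'$. Then one of $\|\alpha(s')\|^2$ and $\|\beta(s')\|^2$ is at most $C^m\Theta$. By the bound on $J$, so is the other. Now \eqref{eq:forward} gives $\|W(s)\|^2\leq C^m\Theta$. Hence $M^2\leq C^m(\cF^2+M\cF)$, and so $M\leq C^m\cF$. The bound on $D$ follows from \eqref{eq:poly}.
\end{proof}

\begin{theorem}[Three-slice inequality]\label{thm:three}
Let $W\in\cW([s_1,s_2],F)$. Then
\begin{equation}\label{eq:three}
\sup_{[s_1,s_2]}\|W\|+\Big(\int_{s_1}^{s_2}\|R\|_\cV^2\Big)^{1/2}\leq C^m\Big(\|\Pi^+W(s_1)\|+\|\Pi^-W(s_2)\|+\int_{s_1}^{s_2}\|F\|\Big).
\end{equation}
\end{theorem}

\begin{proof}
We extend $W$ to $\R$ so that Proposition~\ref{prop:line} applies.

\step1 Let $p=\Pi^-W(s_2)$. For $s\geq s_2$, take the Neumann solution of $W'+(L-m)W=0$ with initial value $W(s_2)-p$. Add to it the Neumann solution with initial value $p$, multiplied by a cutoff that decreases from $1$ to $0$ on $[s_2,s_2+1/m]$. The resulting forcing has norm at most $3\|p\|$ in $L_1(\cH)$. As $s\to+\infty$, this extension converges exponentially in $\cV$ to an element of $\cN_m$.

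\step2 Write $W(s_1)=q+g$, where $q\in\cD_{\leq m}$ and $g=\Pi^+W(s_1)$. The polynomial Dirichlet solution with value $q$ at $s_1$ exists for all $s\leq s_1$. As $s\to-\infty$, it converges exponentially to an element of $\cD_m$.

To account for $g$, write $g=\sum_ig_i$, where each $g_i$ is a finite sum of elements of the $\cD_j$ with $j>m$, and $\sum\|g_i\|\leq2\|g\|$. The polynomial Dirichlet solution with value $g_i$ at $s_1$ has norm at most $2\|g_i\|$ on some interval $[s_1-\varepsilon_i,s_1]$ with $\varepsilon_i\leq1$. Multiply it by a cutoff that increases from $0$ to $1$ on this interval, and sum over $i$. By the linear energy estimate, the sum converges in $C(\cH)\cap L_2(\cV)$. It is a Dirichlet solution that vanishes for $s\leq s_1-1$, equals $g$ at $s_1$, and has forcing of norm at most $4\|g\|$ in $L_1(\cH)$. For $s\leq s_1$, we define $W$ as the sum of the two Dirichlet solutions.

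The extended function belongs to $\cW$ and satisfies the hypotheses of Proposition~\ref{prop:line}. This gives \eqref{eq:three}.
\end{proof}

Applied to $W=e^{ms}(U_1-U_2)$, the theorem contains \eqref{eq:intro-three}. We also need it on half-lines.

\begin{corollary}\label{cor:half}
Let $W\in\cW(I,F)$ be bounded in $\cH$, where $I$ is unbounded and $F\in L_1(I;\cH)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $R\in L_2(I;\cV)$, and $\min\{\|\alpha\|,\|\beta\|\}\to0$ in the mean at each infinite end of $I$.
\item If $W$ is of Dirichlet type at $-\infty$, then \eqref{eq:three} holds with $s_1=-\infty$ and without the term $\Pi^+W(s_1)$. If $W$ is of Neumann type at $+\infty$, then it holds with $s_2=+\infty$ and without the term $\Pi^-W(s_2)$. The two may be combined.
\item Suppose that $I$ is unbounded above. Then each sequence $s_j\to+\infty$ has a subsequence along which $W(s_j+\cdot)$ converges in $L_{2,\loc}(\R;\cV)$ to a constant element of $\cE$. All these limits lie in $\cN_m$ if and only if $W$ is of Neumann type at $+\infty$.
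\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{eq:three} and Lemma~\ref{lem:alt}(i). For (ii), use \eqref{eq:three} along sequences $a_j$, $b_j$ chosen as in the proof of Proposition~\ref{prop:line}, and note that
\begin{equation}\label{eq:kill}
\Pi^+W=\Pi^+(\alpha+R),\qquad\Pi^-W=\Pi^-(\beta+R).
\end{equation}
For (iii), note that $\omega(s_j)$ is bounded, and that $W(s_j+\cdot)-\omega(s_j)\to0$ in $L_{2,\loc}(\R;\cV)$ by (i) and Lemma~\ref{lem:slow}.
\end{proof}

\section{Classification of ancient solutions}\label{sec:ancient}

Recall the definition \eqref{eq:Am} of $\cA_m$. We apply Lemma~\ref{lem:point} with $r=\sqrt2\|(x,t)\|$, and dominated convergence in the other direction. This shows that the elements of $\cA_m$ are exactly the free flows $U$ on $\R$ such that, as $s\to-\infty$, $e^{ms}\|U(s)\|$ stays bounded if $m$ is odd, and tends to zero if $m$ is even. In both cases
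\begin{equation}\label{eq:Dtype}
e^{ms}U\ \text{ is of Dirichlet type at }-\infty .
\end{equation}
For even $m$ this is obvious. For odd $m$ it follows from Corollary~\ref{cor:half}(i) and Lemma~\ref{lem:alt}(ii).

\begin{theorem}[Classification of ancient solutions]\label{thm:ancient}
For every $m\geq1$, the map that sends $u\in\cA_m$ to its moments
\[
\mu_k(u)=\int_{\R^n_+}x^k\,u(x,-1)\,G(x,-1)\,dx,\qquad|k|<m,\quad k_n\text{ even},
\]
is a bijection of $\cA_m$ onto $\R^{N_m}$, where $N_m$ is the number of such multi-indices. For $u_1,u_2\in\cA_m$ we have
\[
|u_1(x,t)-u_2(x,t)|\leq C_{n,m}\,(1+\|(x,t)\|)^m\max_k|\mu_k(u_1)-\mu_k(u_2)| .
\]
\end{theorem}

\begin{proof}
The moments are linear coordinates of $\Pi^-U(0)\in\cN_{<m}$.

\step1 \emph{Uniqueness.} By \eqref{eq:Dtype} and Corollary~\ref{cor:half}(ii), any $U_1,U_2\in\cA_m$ satisfy
\begin{equation}\label{eq:lip}
\sup_{s\leq0}e^{ms}\|U_1(s)-U_2(s)\|\leq C^m\|\Pi^-(U_1-U_2)(0)\| .
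\end{equation}
Lemma~\ref{lem:point}, with $r=\sqrt2(1+\|(x,t)\|)$, turns this into the stated estimate.

\step2 \emph{Solutions on finite intervals.} For $\tau>0$, consider the continuous map
\[
\Psi_\tau:\cD_{\leq m}\to\cN_{<m},\qquad\Psi_\tau(q)=\Pi^-T_\tau q .
\]
Apply \eqref{eq:three} on $[-\tau,0]$ to $W=e^{ms}(T_{s+\tau}q_1-T_{s+\tau}q_2)$. Since $\Pi^+W(-\tau)=0$, we get
\[
e^{-m\tau}\|q_1-q_2\|\leq C^m\|\Psi_\tau(q_1)-\Psi_\tau(q_2)\| .
\]
So $\Psi_\tau$ is injective and has closed image. The two spaces have the same dimension, so the image is also open, by invariance of domain. Hence $\Psi_\tau$ is onto.

\step3 \emph{Existence.} Given $p\in\cN_{<m}$, put $U_\tau(s)=T_{s+\tau}\Psi_\tau^{-1}(p)$. Then $\Pi^-U_\tau(0)=p$. By \eqref{eq:three} on $[-\tau,\sigma]$, where $-\tau\leq\sigma\leq0$,
\begin{equation}\label{eq:cone-anc}
\sup_{-\tau\leq s\leq\sigma}e^{ms}\|U_\tau(s)\|\leq C^me^{m\sigma}\|\Pi^-U_\tau(\sigma)\| .
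\end{equation}
In particular, $\|U_\tau(s)\|\leq C^me^{-ms}\|p\|$ for $-\tau\leq s\leq0$. The map $T_1$ sends bounded sets to precompact sets, and it is a contraction. So, along a sequence $\tau\to\infty$, the $U_\tau$ converge locally uniformly in $\cH$ to a free flow $U$ on $\R$. It satisfies $\Pi^-U(0)=p$, and $W=e^{ms}U$ is bounded for $s\leq0$. If $m$ is odd, we are done.

Let $m$ be even. By Corollary~\ref{cor:half}(i) and Lemma~\ref{lem:alt}(ii), both $R$ and $\beta$ tend to zero in the mean as $s\to-\infty$. By \eqref{eq:kill}, so does $\Pi^-W$. In the limit, \eqref{eq:cone-anc} gives $\sup_{s\leq\sigma}\|W(s)\|\leq C^m\|\Pi^-W(\sigma)\|$ for every $\sigma\leq0$. Hence $W(s)\to0$ as $s\to-\infty$, and $U\in\cA_m$.
\end{proof}

\begin{remark}
The set $\cA_m$ is invariant under translations in $s$. So the theorem, and \eqref{eq:lip}, hold with any $s_0$ in place of $0$. In particular, a sequence in $\cA_m$ that is bounded at one time has a subsequence that converges, locally uniformly in $\cH$, to an element of $\cA_m$.

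As an example, $\cA_1$ consists of the functions $a$ and $-ax_n$ with $a\geq0$, since their zeroth moments already fill $\R$. The $n$-dimensional set $\cA_2$ contains the functions $a\Re(x'\cdot e-b+ix_n)^{3/2}$, where $|e|=1$ and $b\in\R$.
\end{remark}

\section{Taylor expansions}\label{sec:taylor}

\begin{proposition}[Existence and uniqueness of approximants]\label{prop:approx}
Let $U$ be a flow on $\R$ with forcing $F$. Suppose that $U(s)=0$ for $s\leq s_0$, and that $\cF=\int_\R e^{ms}\|F\|\,ds<\infty$. Then there is a unique $P\in\cA_m$ such that $e^{ms}(U-P)$ is of Neumann type at $+\infty$. It satisfies
\begin{equation}\label{eq:approx}
\|U(s)-P(s)\|\leq C^m\cF e^{-ms}\quad\text{for all }s\in\R .
\end{equation}
Moreover, let $U_j$ be such flows, with the same $s_0$. If $U_j\to U$ locally uniformly in $\cH$ and $e^{ms}F_j\to e^{ms}F$ in $L_1(\R;\cH)$, then $P_j\to P$.
\end{proposition}

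\begin{proof}
\step1 If $P$ and $P'$ both have the stated property, then $e^{ms}(P-P')$ has zero forcing, is of Dirichlet type at $-\infty$, and is of Neumann type at $+\infty$. By Corollary~\ref{cor:half}(ii), it vanishes.

\step2 For $\tau>s_0$, Theorem~\ref{thm:ancient} provides $P^\tau\in\cA_m$ with $\Pi^-P^\tau(\tau)=\Pi^-U(\tau)$. The function $W^\tau=e^{ms}(U-P^\tau)$ is of Dirichlet type at $-\infty$. By Corollary~\ref{cor:half}(ii) and Theorem~\ref{thm:three}, for all $s\leq\tau$,
\begin{equation}\label{eq:cone}
\|W^\tau(s)\|\leq C^m\cF,\qquad\|W^\tau(s)\|\leq C^m\Big(\|\Pi^+W^\tau(s)\|+\int_s^\infty e^{m\sigma}\|F\|\,d\sigma\Big).
\end{equation}
In particular, $P^\tau(s_0)$ is bounded. So $P^\tau\to P\in\cA_m$ along a sequence $\tau\to\infty$. The function $W=e^{ms}(U-P)$ satisfies \eqref{eq:cone} for all $s$, which gives \eqref{eq:approx}.

\step3 We claim that any such $W$ is of Neumann type at $+\infty$. By \eqref{eq:cone} and \eqref{eq:kill}, we have $\|\beta\|\leq C^m(\|\alpha\|+\|R\|)+o(1)$ as $s\to+\infty$. Therefore
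\[
\|\beta\|\leq C^m\big(\min\{\|\alpha\|,\|\beta\|\}+\|R\|\big)+o(1).
\]
The right-hand side tends to zero in the mean, by Corollary~\ref{cor:half}(i). This proves the existence.

\step4 For the last assertion, note that the functions $e^{ms}(U_j-P_j)$ satisfy \eqref{eq:cone} for all $s$, with $F_j$ in place of $F$. So the $P_j$ are precompact. For any limit point $P'$, the function $e^{ms}(U-P')$ satisfies \eqref{eq:cone}. By steps (3$^\circ$) and (1$^\circ$), $P'=P$.
\end{proof}

The condition that defines $P$ involves only the behavior of $U$ as $s\to+\infty$, up to errors $o(e^{-ms})$. Thus $P$ is defined for flows on a half-line, and it is not affected by cutting off the solution away from the origin. We call it the \emph{$m$-th Taylor approximant} of the solution at the origin, and we denote it by $P_m$.

\begin{theorem}[Taylor expansion at an arbitrary point]\label{thm:taylor}
Let $u$ be a bounded solution in $Q_1^+$ with zero obstacle, and let $m\geq1$. There is a unique $P_m\in\cA_m$ with the following two properties:
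\begin{enumerate}[label=\textup{(\roman*)}]
\item $u-P_m=O(\|(x,t)\|^m)$ near the origin, for $t\leq0$;
\item every limit of $r^{-m}(u-P_m)(rx,r^2t)$ in $L_{2,\loc}(\R^n_+\times(-\infty,0))$, along a sequence $r\to0$, is a caloric polynomial that is even in $x_n$.
\end{enumerate}
It satisfies
\begin{equation}\label{eq:rem}
|u(x,t)-P_m(x,t)|\leq C^m\big(|x|^2+m|t|\big)^{m/2}\sup_{Q_1^+}|u|\quad\text{in }Q_{1/2}^+ .
\end{equation}
Moreover, $P_m$ depends continuously on $u$ with respect to uniform convergence, and hence on the center of the expansion.
\end{theorem}

Condition (ii) is a normalization. If the origin lies outside the coincidence set, then $P_m$ agrees up to degree $m-1$ with the Taylor series of $u$, which is even in $x_n$. In the interior of the coincidence set the series is odd, and (ii) makes $P_m$ agree with it up to degree $m$.

\begin{proof}
We may assume that $\sup|u|=1$. Let $\tilde u=\psi u$, where $\psi(x,t)\geq0$ is smooth, is even in $x_n$, equals $1$ on $Q_{1/2}^+$, and vanishes for $|x|\geq3/4$ and for $t\leq-9/16$. Then $\tilde u$ gives a flow on $\R$. By \eqref{eq:local}, its right-hand side $f$ is bounded by $C$. It vanishes in $Q_{1/2}^+$ and for $t\leq-1$. Hence $\|f\|_r\leq Ce^{-c/r^2}$, and
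\[
\cF=2\int_0^1r^{1-m}\|f\|_r\,dr\leq C^mm^{m/2} .
\]
Proposition~\ref{prop:approx} gives $P_m$, with $\|\tilde u-P_m\|_r\leq(C\sqrt m\,r)^m$ for all $r>0$.

Given $(x,t)\in Q_{1/2}^+$ with $t<0$, apply Lemma~\ref{lem:point} with
\[
r^2=2|t|+|x|^2/m .
\]
The first term there is at most $Ce^{m/4}(C\sqrt m\,r)^m$. If $|x|\leq1/4$ and $r\leq1/2$, then the second term is at most $Ce^{-c/r^2}\leq(C\sqrt m\,r)^m$. Otherwise it is at most $C$, while $\sqrt m\,r\geq1/4$. Since $mr^2\leq2(|x|^2+m|t|)$, this proves \eqref{eq:rem}. The case $t=0$ follows by continuity.

If $P\in\cA_m$ satisfies (i), then $e^{ms}(\tilde U-P)$ is bounded. By Corollary~\ref{cor:half}(iii), condition (ii) then holds if and only if this function is of Neumann type at $+\infty$. So (ii) and the uniqueness follow from Proposition~\ref{prop:approx}. The continuity follows from the last assertion of that proposition, since by \eqref{eq:local} uniform convergence of the solutions implies uniform convergence of the functions $f$.
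\end{proof}

\begin{corollary}[Convergence on the time slice]\label{cor:slice}
There is $c>0$, depending only on $n$, such that
\[
|u(x,0)-P_m(x,0)|\leq2^{-m}\sup|u|\quad\text{for }x\in B_c^+\text{ and all }m .
\]
If $u_1,u_2$ are solutions in $Q_1^+$ with zero obstacle, and $u_1-u_2$ vanishes to infinite order at the origin, then $u_1(\cdot,0)=u_2(\cdot,0)$ in $B_1^+$.
\end{corollary}

\begin{proof}
The first claim is \eqref{eq:rem} at $t=0$. For the second, rescale so that the solutions are bounded. They have the same approximants, so they agree at time $0$ near the origin. Caloric functions are analytic in $x$ in the open half-ball, and the claim follows.
\end{proof}

\begin{remark}
For local solutions, one cannot expect $P_m\to u$ at times $t<0$. Let $w=\sum_jg^{(j)}(t)x_n^{2j}/(2j)!$ be Tychonoff's caloric function, where $g(t)=e^{-1/t^2}$. For small $\varepsilon$, the function $1+\varepsilon w$ is a solution in $Q_1^+$, and all its approximants equal $1$.
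\end{remark}

We now turn to obstacles of finite smoothness.

\begin{theorem}[Taylor expansion for general obstacles]\label{thm:obstacle}
Let $v$ solve \eqref{eq:heat}--\eqref{eq:sig} with $\varphi\in H^{\ell,\ell/2}(Q_1')$, $\ell\geq2$, and let $\tilde q$ be as in \eqref{eq:reduce}. For every integer $1\leq m<\ell$ there is $P_m\in\cA_m$ such that
\[
v(x,t)=\tilde q(x,t)+P_m(x,t)+O(\|(x,t)\|^m),\qquad t\leq0 .
\]
If the origin is a free boundary point of frequency $\kappa<m$, then $v$ and $P_m$ have the same blowups there, along the same sequences of radii.
\end{theorem}

\begin{proof}
Let $u$ be the function \eqref{eq:reduce}, multiplied by a cutoff in $t$. Its forcing satisfies $\|F(s)\|\leq C'e^{-\ell s}$, where $C'$ depends on $v$ and $\varphi$. Since $m<\ell$, Proposition~\ref{prop:approx} gives $P_m$ with $\|u-P_m\|_r=O(r^m)$.

Apply Lemma~\ref{lem:point} with $r=\sqrt2\|(x,t)\|$. The second term there is $O(r^\ell)$, so $u-P_m=O(\|(x,t)\|^m)$. Near the origin, $v-\tilde q-u=\varphi-q=O(\|(x,t)\|^\ell)$. This proves the expansion.

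If $\kappa<\kappa'<m$, then $H_{u-P_m}(r)=O(r^{2m})$, while $H_u(r)\geq r^{2\kappa'}$ for small $r$. So the normalized rescalings of $u$ and of $P_m$ have the same limits.
\end{proof}

\begin{remark}\label{rem:open}
Parabolic dilations act on $\cA_m\cong\R^{N_m}$, and they commute with multiplication by positive constants. They therefore define a flow on the sphere $S^{N_m-1}$. The homogeneous solutions of degree less than $m$ are fixed points of this flow. By Theorem~\ref{thm:obstacle}, the blowups of any solution at a point of frequency $\kappa<m<\ell$ are, up to normalization, the limit points of one of its orbits. So the uniqueness of blowups is a question about a finite-dimensional flow, which does not depend on the obstacle. We do not know whether all its orbits converge.
\end{remark}

\section{Convergence in strips}\label{sec:strip}

The factor $C^m$ in \eqref{eq:approx} limits the region where we know that $P_m\to u$. It comes from Lemma~\ref{lem:alt}(i) and from \eqref{eq:forward}. For Gaussian solutions it can be replaced by a power of $m$, at the cost of a logarithm.

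We call a sequence $(P_m)_{m\geq1}$ with $P_m\in\cA_m$ a \emph{formal solution} if each $P_m$ is the $m$-th Taylor approximant of $P_{m+1}$. The approximants of a Gaussian solution $u$ form a formal solution, because $\|u-P_{m+1}\|_r=O(r^{m+1})$.

\begin{theorem}[Convergence of the Taylor expansion]\label{thm:strip}
Let $0<\rho\leq\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $u$ be a Gaussian solution in $S_\rho^+$, for instance a solution with zero obstacle and polynomial growth. Its Taylor approximants at the origin satisfy
\begin{equation}\label{eq:strip}
\|u-P_m\|_r\leq Cm^C\Big(1+\log\frac{r_0}r\Big)^{1/2}\Big(\frac r{r_0}\Big)^m\|u\|_{r_0},\qquad0<r\leq r_0<\rho .
\end{equation}
In particular, $P_m\to u$ locally uniformly in $\overline{\R^n_+}\times(-\rho^2,0]$.
\item The map $u\mapsto(P_m)$ is a bijection from the Gaussian solutions in $S_\rho^+$ onto the formal solutions such that
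\begin{equation}\label{eq:root}
\limsup_{m\to\infty}\|P_m\|_r^{1/m}\leq1\quad\text{for all }r<\rho .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
\step1 By scaling, we may assume that $r_0=1$ and $\|U(0)\|=1$. Then $\|U(s)\|\leq1$ for $s\geq0$. Let $\chi(s)$ vanish for $s\leq0$ and increase linearly to $1$ on $[0,1/m]$. Put
\[
W=e^{ms}(\chi U-P_m).
\]
Its forcing $e^{ms}\chi'U$ is supported in $[0,1/m]$, and has norm $\cF\leq3$ in $L_1(\cH)$. By \eqref{eq:Dtype}, Proposition~\ref{prop:approx}, and Corollary~\ref{cor:half}(i), the function $W$ satisfies the hypotheses of Proposition~\ref{prop:line}. With $M=\sup_{[0,1]}\|W\|$, the estimate \eqref{eq:poly} gives
\begin{equation}\label{eq:DM}
D+\sup|J|\lesssim1+M .
\end{equation}

\step2 On $[-1,0]$ we have $-W=e^{ms}P_m$, so Lemma~\ref{lem:alt}(ii) applies. Choose $s_1\in(-1,0)$ at which it holds and at which $\|R(s_1)\|_\cV^2\leq D$. Then one of $\|\alpha(s_1)\|^2$ and $\|\beta(s_1)\|^2$ is $\lesssim1+M$. By \eqref{eq:DM}, so is the other. Hence the function $\omega$ of Lemma~\ref{lem:slow} satisfies $\|\omega(s_1)\|^2\lesssim1+M$. Integrating the bound for $\omega'$, we obtain
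\[
\|\omega(s)\|^2\lesssim(2+s)(1+M)\quad\text{for }s\geq-1 .
\]
Given $s\geq0$, choose $s'\in[s-1/m,s]$ with $\|R(s')\|_\cV^2\leq mD$. By \eqref{eq:forward} on $[s',s]$ and Lemma~\ref{lem:slow},
\[
\|W(s)\|^2\leq C(\|W(s')\|^2+1)\lesssim(1+s)(1+M).
\]
Taking the supremum over $[0,1]$, we get $M^2\lesssim1+M$, and so $M\lesssim1$. Thus $\|W(s)\|^2\lesssim1+s$ for $s\geq0$. Since $e^{ms}(1-\chi)\|U\|\leq3$, this proves \eqref{eq:strip}. The locally uniform convergence follows from Lemma~\ref{lem:point}.

\step3 By (i), the map in (ii) is injective. Its image satisfies \eqref{eq:root}, by \eqref{eq:strip} with $r_0=r$.

Conversely, let $(P_m)$ be a formal solution that satisfies \eqref{eq:root}. Applying \eqref{eq:strip} to $P_{j+1}$, we get, for $r<r_0<\rho$,
\[
\|P_{j+1}-P_j\|_r\leq Cj^C\Big(1+\log\frac{r_0}r\Big)^{1/2}\Big(\frac r{r_0}\Big)^j\|P_{j+1}\|_{r_0} .
\]
By \eqref{eq:root}, these bounds are summable in $j$. So $P_j$ converges to a free flow on $(-\log\rho,\infty)$, that is, to a Gaussian solution $u$. Summing over $j\geq m+1$, we find
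\[
\|u-P_{m+1}\|_r=O\big(r^{m+1}|\log r|^{1/2}\big)\quad\text{as }r\to0 .
\]
Hence $u$ and $P_{m+1}$ have the same $m$-th approximant, which is $P_m$.
\end{proof}

We end with two consequences. The second is a backward density property of the kind proposed by Bardos and Tartar \cite{BT} for the Navier--Stokes equations.

\begin{corollary}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u_1,u_2$ are Gaussian solutions in $S_\rho^+$, and $\|u_1-u_2\|_r=O(r^j)$ as $r\to0$ for every $j$, then $u_1=u_2$ in $S_\rho^+$.
\item The slices $P(\cdot,-1)$ of the ancient solutions $P$ of polynomial growth are dense in $L_2(\R^n_+,G(\cdot,-1))$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), the two solutions have the same approximants, and we apply Theorem~\ref{thm:strip}(i). For (ii), let $g\in\cH$, and let $P_m$ be the approximants of the flow $T_sg$. For each $\varepsilon>0$, \eqref{eq:strip} gives $P_m(\varepsilon)\to T_\varepsilon g$ as $m\to\infty$. Moreover, $P_m(\varepsilon+\cdot)\in\cA_m$, and $T_\varepsilon g\to g$ as $\varepsilon\to0$.
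\end{proof}

\end{document}
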